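\documentclass[12pt,british]{article}
\usepackage{babel,amsmath,amsthm,amssymb,fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\title{Nielsen Classes in Simple Groups of Bounded Rank,\\ in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Wiegold conjecture predicts that all generating $n$-tuples of a finite simple group are Nielsen equivalent when $n\geq3$. We prove that in a simple group of Lie type of rank $r$, over any finite field, and for every $n\geq7$, a single Nielsen class contains all generating $n$-tuples having an entry of order greater than a constant $C(r)$. We also prove the corresponding statement for simple algebraic groups over any algebraically closed field. The main tool is a rigidity theorem for families of local systems on a punctured sphere, valid in every characteristic. For $n\geq5$ it also gives the Formanek--Zelmanov--Lubotzky conjecture in positive characteristic, and the baby Wiegold conjecture for all but finitely many groups of each rank.
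\end{abstract}

\section{Introduction}

Two generating $n$-tuples of a group $S$ are \emph{Nielsen equivalent} if they lie in one orbit of $\Aut(F_n)$. This notion governs the lifting of generators: a generating $n$-tuple lifts through an epimorphism $F_n\to S$ to generators of $F_n$ exactly when it is Nielsen equivalent to the image of the basis. In their work on lifting generators in Lie groups, Cohen and Vigdorovich \cite{CV24} point out that for finite simple $S$ and $n\geq3$ this lifting problem is the Wiegold conjecture, according to which there is only one Nielsen class.

Avni and Garion \cite{AG08} proved the conjecture for groups of Lie type when $n$ is large in terms of the rank. In our main theorem the number of generators is an absolute constant, and the field is arbitrary.

\begin{thm}\label{thm:main}
For every $r$ there is a constant $C(r)$ with the following property. Let $S$ be a finite simple group of Lie type of rank at most $r$, and let $n\geq7$. Then the generating $n$-tuples of $S$ having an entry of order greater than $C(r)$ are all Nielsen equivalent.
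\end{thm}

So in any other Nielsen class, every primitive element of $F_n$ is sent to an element of order at most $C(r)$. We deduce the theorem from its counterpart for algebraic groups.

\begin{thm}\label{thm:alg}
Let $G$ be a connected adjoint simple algebraic group over an algebraically closed field, and let $n\geq7$. If $x\in G^n$ generates a Zariski dense subgroup and has an entry of infinite order, then the $\Aut(F_n)$-orbit of $x$ is Zariski dense in $G^n$.
\end{thm}

Most of the work lies in the next result. A \emph{family} of representations of a group $\pi$ is a homomorphism $\pi\to\GL_N(k[T])$, where $T$ is an irreducible affine variety over an algebraically closed field $k$. It is \emph{constant} on a subgroup if the characteristic polynomial of each element of that subgroup has coefficients in $k$.

\begin{thm}\label{thm:rigid}
Let $\pi$ be the fundamental group of a sphere with at least five punctures. Suppose that, for every simple closed curve enclosing two punctures, a family of representations of $\pi$ is constant on the fundamental groups of both sides. Then it is constant on $\pi$.
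\end{thm}

\begin{cor}\label{cor:main}
Let $K$ be a field of positive characteristic.
\begin{enumerate}
\item If $n\geq4$ and $F_n\to\GL_N(K)$ has finite image on every free factor of rank three, then it has finite image.
\item If $n\geq5$, every homomorphism $\Aut(F_n)\to\GL_N(K)$ has finite image on the inner automorphisms.
\item Given $r$ and $n\geq5$, only finitely many finite simple groups of Lie type of rank at most $r$ are quotients of $F_n$ by a characteristic subgroup.
\end{enumerate}
\end{cor}

Theorem \ref{thm:main} falls short of the Wiegold conjecture: the rank is bounded, $n\geq7$, and there is a condition on the order. For large $S$, removing that condition amounts to the following problem of Burnside type, which we do not solve.

\begin{question}
Fix $m$, $r$ and $n\geq7$. Are only finitely many simple groups of Lie type of rank at most $r$ quotients of $F_n/\langle w^m: w\text{ primitive}\rangle$?
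\end{question}

\subparagraph{Earlier Work.}
See \cite{Lub11} for the history of the conjecture. Its analogues for compact Lie groups and algebraic groups are studied in \cite{CDM26,CV26} when $n$ is large in terms of the group, and dense orbits for compact Lie groups are obtained in \cite{NO26}. Hanany \cite{Han26} proved that complex representations of $\Aut(F_n)$, $n\geq3$, are virtually unipotent on the inner automorphisms. This is the Formanek--Zelmanov--Lubotzky conjecture in characteristic zero, and he deduced statement (3) for groups over prime fields, with $n\geq3$. The idea of moving one puncture of a sphere and applying non-abelian Hodge theory is used in his proof. Shafarevich morphisms, on which that proof rests, exist in positive characteristic by Deng and Yamanoi \cite{DY24}. They apply when a representation has a finite orbit under the mapping class group. The members of a family in Theorem \ref{thm:rigid} are not known in advance to have finite orbits, and this is the difficulty we have to overcome.

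\paragraph{Paper Overview.}
Section \ref{sec:pre} collects facts on norms and filtrations. In Section \ref{sec:harm} we use harmonic maps to prove an inequality for modular representations of finite groups, with a constant independent of the dimension. In Section \ref{sec:fam} we apply it to spaces of sections of growing dimension. This shows that the degree of functions on a family, as measured by a curve, can always be lowered by changing the curve, and Theorem \ref{thm:rigid} follows. Section \ref{sec:alg} proves Theorem \ref{thm:alg}, and Section \ref{sec:fin} proves Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\section{Preliminaries}\label{sec:pre}

\subsection{Norms}

Let $V$ be a finite-dimensional vector space over a discretely valued field. The ultrametric norms on its completion form the extended building $\mathcal B(V)$ of $\GL(V)$; see \cite{BT}. Two norms have a common orthogonal basis. The logarithms of their ratios on this basis form their \emph{relative position}, whose Euclidean length is a complete CAT(0) metric $d$. We regard lattices as norms. Passing to the induced norm on the graded space of a flag does not increase distances. If the field is enlarged, $\mathcal B(V)$ is a closed convex subset of the new building. The nearest point projection onto it is $\GL(V)$-equivariant and $1$-Lipschitz, so it does not increase the Busemann function of any ray in $\mathcal B(V)$.

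A decreasing filtration $\Xi$ of $V$, indexed by rational numbers, has \emph{weight} $\sum_a a\dim\gr_a\Xi$, and we put $|\Xi|^2=\sum_a a^2\dim\gr_a\Xi$. If a group $H$ acts on $V$, we call $\Xi$ \emph{$H$-semistable} if $V$ has weight zero and every submodule has weight at most zero. When the indices are integers, put $\Lambda(\Xi)=\bigotimes_a(\det\gr_a\Xi)^{\otimes a}$. A norm $y$ induces a norm on this line. For $0\neq v\in\Lambda(\Xi)$, the function $y\mapsto\log|v|_y$ is $|\Xi|$ times a Busemann function.

Now let $V$ and $\Xi$ be defined over a field $k$, and let $y$ be a norm on $V((t^{1/e}))$, where $\log|t|=-1$. For a subquotient $Q$ of $V$, let $c_y(Q)$ be the logarithm of the induced norm of a $k$-rational generator of $\det Q$. Put
\[
\langle y,\Xi\rangle=-\sum_a a\,c_y(\gr_a\Xi).
\]
This is concave and $|\Xi|$-Lipschitz in $y$, and vanishes at the standard lattice $o$. If $\Xi$ is $H$-semistable, it is at most zero on the fixed set of $H$, since the fixed directions at $o$ are the filtrations by submodules.

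\begin{lem}\label{lem:integral}
Let a reductive group act on an affine variety $Y$ over an algebraically closed field $k$, and let $K\supseteq k$ carry a discrete valuation trivial on $k$. If all invariant functions are integral at $x\in Y(K)$, then some translate of $x$ over a discretely valued extension is integral.
\end{lem}

\begin{proof}
Embed $Y$ in a representation $W$ and apply semistable replacement \cite[Lemma 5.3]{Mum77} to $(1,x)\in k\oplus W$. We get a group element $g$ and a scalar $c$ such that $c(1,gx)$ is integral and some homogeneous invariant $f$ of positive degree is a unit there. Since $c$ and $f(1,x)$ are integral, $c$ is a unit.
\end{proof}

\subsection{Multifiltered Spaces}

Fix a finite probability space of indices $\beta$, with expectation $\E$. Let $Q$ be a finite-dimensional space over an algebraically closed field $k$, with an increasing filtration for each $\beta$. The \emph{cost} of a vector is the least index at which it appears. The total cost is $c_\beta(Q)=\sum_b b\dim\gr^\beta_bQ$, and the \emph{mean cost} is $\E c_\beta(Q)/\dim Q$. Let $\tau(Q)$ be the largest mean cost of a nonzero quotient, with $\tau(0)=-\infty$.

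A surjection that does not increase costs does not increase $\tau$, and $\tau(Q)\leq\max\{\tau(Q'),\tau(Q/Q')\}$ for a subspace $Q'$. A subspace $W\neq0$ of least mean cost has $\tau(W)$ at most the mean cost of $Q$. Finally, $\tau(Q\otimes Q')=\tau(Q)+\tau(Q')$, by the tensor product theorem for multifiltered spaces, which holds in every characteristic \cite{Fal95,And11}.

The next lemma is a variant of the arithmetic Nakai--Moishezon criterion of Zhang and of Chen--Moriwaki \cite{Zha95,CM}.

\begin{lem}\label{lem:nakai}
Let $A=\bigoplus_{\ell\geq0}A_\ell$ be a finitely generated graded algebra with $A_0=k$, with a multiplicative filtration for each $\beta$. If $\tau'<\limsup\tau(A_\ell)/\ell$, then $A$ has a graded quotient domain $D\neq k$ in which every nonzero $D_\ell$, $\ell\geq1$, has mean cost greater than $\tau'\ell$.
\end{lem}

\begin{proof}
Choose a homogeneous ideal $I$ maximal among those for which the bound $\tau((A/I)_\ell)\leq\tau'\ell+O(1)$ fails, and put $D=A/I$. If a homogeneous $f\notin I$ were a zero divisor in $D$, then $D$ would be an extension of $A/(I,f)$ by $f\cdot A/(I:f)$, and would satisfy the bound. So $D$ is a domain. If $D_a\neq0$ had mean cost at most $\tau'a$, it would contain some $W\neq0$ with $\tau(W)\leq\tau'a$. Then
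\[
\tau(D_\ell)\leq\max\{\tau'a+\tau(D_{\ell-a}),\ \tau((D/WD)_\ell)\},
\]
and the bound for $D$ would follow by induction on $\ell$.
\end{proof}

\section{Harmonic Maps}\label{sec:harm}

Let the fundamental group of a sphere with at least three punctures act on $\mathcal B(V)$ through $\GL(V)$, over a local field, with the loops around the punctures acting with finite order. Given the positions of the punctures and a marking, let $\mathrm{En}$ be the infimum of $\frac1{2\pi}\int|du|^2$ over equivariant maps $u$. Here we fix a finite Galois cover, branched at the punctures, that kills the local monodromies, and require $u$ to be Lipschitz on the resulting closed surface. The following is a version for buildings of a theorem of Toledo \cite{Tol12}. The proof uses Sampson's Bochner formula.

\begin{lem}\label{lem:toledo}
If the punctures vary holomorphically over a disc $\Delta$, then $\mathrm{En}$ is subharmonic on $\Delta$.
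\end{lem}

\begin{proof}
The function $\mathrm{En}$ is continuous, since nearby surfaces are almost conformally equivalent. After shrinking $\Delta$, the covers form a K\"ahler surface $\mathcal C\to\Delta$ with compact fibres.

Let $u$ be an equivariant map that is harmonic for some K\"ahler metric on $\mathcal C$. By Gromov and Schoen \cite[Theorems 2.4 and 6.4]{GS92}, $u$ is locally Lipschitz, and off a closed set of Hausdorff codimension at least two it is locally a harmonic map $(u_1,\dots,u_N)$ to a Euclidean space. Moreover, on any compact set there are cutoff functions $0\leq\psi_i\leq1$ which vanish near the singular set, tend to $1$ elsewhere, and satisfy $\int|\nabla\nabla u||\nabla\psi_i|\to0$. Inserting them in the inequality $\nabla^*\nabla|\nabla u|^2\leq C-2|\nabla\nabla u|^2$ shows that $\nabla\nabla u$ is locally square integrable. So the bounded form $\alpha=\sum_j i\partial u_j\wedge\bar\partial u_j$ lies in $W^{1,2}_{\mathrm{loc}}$. On the regular set,
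\[
i\partial\bar\partial\alpha=-\sum_j(i\partial\bar\partial u_j)^2\geq0,
\]
because the forms $i\partial\bar\partial u_j$ are primitive. Integration by parts with the $\psi_i$ extends this inequality to $\mathcal C$ in the weak sense. Hence the energy of $u$ on the fibres, a constant multiple of the fibre integral of $\alpha$, is weakly subharmonic on $\Delta$.

Fix $\varepsilon>0$. A partition of unity on $\overline\Delta$ and the convexity of energy give a Lipschitz equivariant map whose energy on every fibre is at most $\mathrm{En}+\varepsilon$. Let $\omega$ be a K\"ahler form invariant under the deck group. Solve the equivariant Dirichlet problem \cite{KS93} with these boundary values for the metric $\omega+s\,\omega_\Delta$. The fibre energies $e_s$ of the solution satisfy $e_s\geq\mathrm{En}$, and minimality gives $\int_\Delta(e_s-\mathrm{En})\leq\varepsilon\,\mathrm{area}(\Delta)+O(1/s)$. So $\mathrm{En}$ is an $L^1$-limit of subharmonic functions.
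\end{proof}

Let $\pi'$ be the fundamental group of a disc with at least three punctures, based on the boundary, and let $z$ be the boundary loop. A curve $\beta$ enclosing two punctures splits $\pi'$ as an amalgam of an outer group $\pi_\beta^+\ni z$ and an inner group $\pi_\beta^-$.

\begin{prop}\label{prop:source}
For every finite quotient $H$ of $\pi'$ there is a finitely supported probability measure on such splittings $\beta$ with the following property. Let $V$ be a finite-dimensional $\Fp[H]$-module with an $H$-semistable filtration $\Xi$. Let $y_\beta,y'_\beta$ be lattices in $V((t^{1/e}))$ fixed by $\pi_\beta^+,\pi_\beta^-$ respectively, with $d(y_\beta,y_\beta')\leq\delta$. Then
\[
\E\langle y_\beta,\Xi\rangle\leq\delta|\Xi|/\sqrt2 .
\]
\end{prop}

\begin{proof}
Place the punctures $p_0,\dots,p_m$, $m\geq2$, in the unit disc, and add a puncture $p_{m+1}$. Let $\kappa$ be the order of $z$ in $H$. Map the new fundamental group onto $\hat H=H\times\mathbb Z/\kappa$, the second coordinate being the winding number about $p_{m+1}$. Moving $\zeta=p_0$ in $\mathbb C\setminus\{p_1,\dots,p_{m+1}\}$ transports this homomorphism through finitely many others, and so defines a finite cover $B$ of that domain. For $1\leq i\leq m$, each end of $B$ over $p_i$ gives, after a choice of marking, a curve $\beta$ enclosing $p_0$ and $p_i$. Give it probability equal to the degree of the end divided by $m\deg B$.

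Replace $V$ by $\bigoplus_{i\in\mathbb Z/\kappa}V$, with $\mathbb Z/\kappa$ shifting the summands and with the filtration $z^i\Xi$ on the $i$-th summand. Replace each lattice by its $\kappa$-fold sum. Both sides of the inequality are multiplied by $\kappa$. Now $\Xi$ is $\hat H$-semistable and is preserved by the boundary loop. We may assume that $\delta>0$, that $\Xi$ has integer indices, and that everything is defined over a finite field.

Split $\Xi$, and let $o'$ be the lattice in which the piece of index $a$ has norm $\exp(-a)$. Put $h=|\Xi|=d(o,o')$. Since $\langle o',\Xi\rangle=h^2$, the line of multiples of $o'$ is at distance $h$ from the fixed set of $\hat H$. Choose generators $a_1,\dots,a_l$ of a finite group whose fixed set is that line. For large $Y$, close up the plane to a sphere by adding punctures with monodromies $z^{-1},a_1,a_1^{-1},\dots,a_l,a_l^{-1}$, placed at $\exp(Y)$ times fixed points of modulus greater than one. All these elements fix $o'$. By Lemma \ref{lem:toledo},
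\[
f_Y=h^2Y-Y^2\,\mathrm{En}
\]
is superharmonic on the part of $B$ where $\log|\zeta|<Y$. We need three estimates as $Y\to\infty$. The last two are uniform on compact subsets of $B$.

(a) \emph{Over a fixed $\zeta_0$ in the unit disc, $f_Y$ is bounded above.} Let an equivariant map have energy $E_1$ on the annulus of radii $1$ and $\exp(Y)$, and $E_2$ elsewhere. The images of the radial segments have average length at most $\sqrt{YE_1}$. The distance from a point to the fixed set of a finite group is at most a constant times its largest displacement by the generators. Represent the generators by families of loops based at the ends of the radial segments, in the two complementary parts, whose conformal types do not depend on $Y$. By Cauchy--Schwarz, the images of the ends are on average within $C\sqrt{E_2}$ of the two fixed sets. Hence $h\leq\sqrt{YE_1}+2C\sqrt{E_2}$, and $\mathrm{En}\geq h^2/(Y+4C^2)$.

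(b) \emph{We have $f_Y\geq-h^2\log^+|\zeta|-o(1)$.} Map the annulus of radii $\max\{1,|\zeta|\}$ and $\exp(Y)$ to the segment from $o$ to $o'$, and extend by constants. The energy is $h^2/(Y-\log^+|\zeta|)$.

(c) \emph{At the end $\beta$ over $p_i$, we have $f_Y\geq r_\beta R-o(1)$}, where $R=\log(\eta/|\zeta-p_i|)>0$, the radius $\eta$ is small and fixed, and $r_\beta=\max\{\langle y_\beta,\Xi\rangle,0\}^2/\delta^2$. Indeed, for $s\geq0$ let $y,y'$ be the points at fraction $s/Y$ of the way from $o$ to $y_\beta,y_\beta'$. Convexity and the first variation formula give
\[
d(y,y')\leq s\delta/Y,\qquad d(y,o')^2\leq h^2-2s\langle y_\beta,\Xi\rangle/Y+o(1/Y).
\]
Map the collar of $\beta$, of logarithmic length $R$, to $[y',y]$, map the large annulus to $[y,o']$, and extend by constants. This gives $f_Y\geq2s\langle y_\beta,\Xi\rangle-s^2\delta^2/R-o(1)$. Now optimise in $s$.

Let $\bar f_Y$ be the average of $f_Y$ over the sheets of $B$. Let $r_i$ be the average of $r_\beta$ over the sheets near $p_i$, and put $r_{m+1}=0$. Suppose that $\sum r_i>h^2$, and choose $c_i<r_i$ with $\sum c_i>h^2$. By (b) and (c), given any $M$, the superharmonic function $\bar f_Y+\sum c_i\log|\zeta-p_i|$ exceeds $M$ on suitable small circles about the $p_i$ and about $\infty$, once $Y$ is large. The minimum principle then contradicts (a). So $m\,\E r_\beta=\sum r_i\leq h^2$, and Cauchy--Schwarz finishes the proof.
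\end{proof}

\section{Families of Representations}\label{sec:fam}

In this section $k=\Fp$ and $G=\GL_N$. For a finitely generated free group $\Gamma$, put $P(\Gamma)=k[\Hom(\Gamma,G)]$, with $G$ acting by conjugation. Let $P(\Gamma)^{\leq b}$ be the largest submodule all of whose weights have Euclidean norm at most $b$. These modules and their tensor products have good filtrations, so they have no higher $G$-cohomology \cite[II.4]{Jan03}.

\subsection{Semi-invariants}

For a dominant weight $\mu$ with sum zero, consider the pairs $(\xi,v)$, where $\xi$ is a filtration of $k^N$ with indices $\mu$ and $v\in\Lambda(\xi)$. The regular functions of $(\xi,v)$ that are linear in $v$ form a dual Weyl module $\nabla_\mu$. With $\pi'$ as in Section \ref{sec:harm}, the algebra $\bigoplus_\mu(\nabla_\mu\otimes P(\pi'))^G$ is finitely generated. Fix a semisimple representation of $\pi'$ over $k$, and let $A=\bigoplus A_\mu$ be the quotient of this algebra by the corresponding maximal ideal of $P(\pi')^G$.

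All representations with this semisimplification, over any extension of $k$, factor through one finite group $H$. Indeed, a fixed subgroup of finite index acts unipotently, hence with bounded exponent and nilpotency class. Take the probability measure of Proposition \ref{prop:source}. Say that an element of $A_\mu$ has $\beta$-cost at most $b$ if it is the image of an element of
\[
\big(\nabla_\mu\otimes P(\pi_\beta^+)\otimes P(\pi_\beta^-)^{\leq b}\big)^G .
\]
Costs are subadditive under products. They are finite because $\pi_\beta^+*\pi_\beta^-\to\pi'$ splits.

\begin{lem}\label{lem:ray}
For each $\mu\neq0$ we have $\limsup\tau(A_{\ell\mu})/\ell\leq\frac34|\mu|$.
\end{lem}

\begin{proof}
\emph{Step 1: finitely generated filtrations.} Choose finitely many dominant weights $\nu_i$ and integers $b_i\geq|\nu_i|$ such that every dominant $a\in\mathbb R^N$ with $(\nu_i,a)\leq b_i$ for all $i$ has $|a|\leq1.01$. Arrange also that the matrix coefficients of the Weyl modules of highest weights $\nu_i$ generate $k[G]$. Let $k[M]\subseteq k[G][t]$ be generated by $t$ and by $t^{b_i}$ times the matrix coefficients of the $i$-th module. Over a valued field with $\log|t|=-1$, an integral point $(t,g)$ of $M$ has $d(o,go)\leq1.01$. Put
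\[
Y_\beta=\operatorname{Spec}\Big(\bigoplus_\ell\nabla_{\ell\mu}\Big)\times\Hom(\pi_\beta^+,G)\times M\times\Hom(\pi_\beta^-,G).
\]
One copy of $G$ acts on the first two factors and on $M$ from the left. Another acts on $M$ from the right and on the last factor. Evaluation at $g=1$ maps $k[Y_\beta]^{G\times G}$ to $\bigoplus_\ell A_{\ell\mu}[t]$. The image is finitely generated, and is the Rees algebra of a multiplicative filtration. The coefficient of $t^b$ in an invariant depends on $g$ through modules with weights of norm at most $b$, so the new costs are at least the old ones. It therefore suffices to prove the lemma for the new costs, which we use from now on.

Let $\tau$ be the upper limit in question. Take $\tau'<\tau$ and a domain $D$ as in Lemma \ref{lem:nakai}. Passing to a Veronese subalgebra, and multiplying $\mu,\tau,\tau'$ by the same integer, we may assume that $D$ and its Rees algebras are generated in degree one. Put $d=\dim\operatorname{Proj}D$ and $s_\beta=\lim c_\beta(D_\ell)/(\ell\dim D_\ell)$. Then $\E s_\beta\geq\tau'$.

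\emph{Step 2: a module of sections.} Choose $0\neq F_0\in D_1$. The point $F\mapsto F/F_0^{\deg F}$ of $\operatorname{Spec}D$ lifts to a triple $(\rho,\xi,v)$ over a finite extension $K$ of the function field of $\operatorname{Proj}D$. Here $\rho$ is a representation of $H$. Let $Z$ be the normalisation of $\operatorname{Proj}D$ in $K$, and let $L$ be the pullback of $\mathcal O(1)$, trivialised generically by $F_0$.

At a prime divisor of $Z$, let $f\in K$ be a local generator of $L$. All invariants are integral at $(\rho,\xi,v/f)$. By Lemma \ref{lem:integral} and nearest point projection, there is an $H$-fixed norm for which $|v/f|\leq1$. The function $\log|v/f|$ is affine on simplices, so we may take the norm to be a lattice. Then $|v/f|=1$, since some invariant of degree one is a unit. At almost all divisors the standard lattice will do. These lattices define a reflexive sheaf $E$ on $Z$ with an action of $H$. It is filtered by the saturated subsheaves determined by $\xi$, and
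\[
\sum_a a\,c_1(\gr_aE)=-L .
\]
For large $\ell$, put $V_\ell=H^0(Z,E\otimes L^\ell)$, with the induced filtration $\Xi$, and put $m_\ell=(L^d)\ell^d/d!$. We use asymptotic Riemann--Roch in the following form: on a normal projective variety of dimension $j$,
\[
\chi(\mathcal F\otimes L^\ell)=\operatorname{rank}(\mathcal F)\,\chi(L^\ell)+\big(c_1(\mathcal F)\cdot L^{j-1}\big)\frac{\ell^{j-1}}{(j-1)!}+O(\ell^{j-2}).
\]
It gives
\begin{equation}\label{eq:weight}
|\Xi|^2=(|\mu|^2+o(1))m_\ell,\qquad \operatorname{weight}(\Xi)=-(d+o(1))m_\ell/\ell .
\end{equation}
Moreover, \emph{every $H$-submodule of $V_\ell$ has weight at most zero}. Indeed, a general fibre of $E$ is $H$-semistable, because the invariant $F_0$ does not vanish there. Evaluation at enough general points embeds $V_\ell$ in a direct sum of such fibres, compatibly with the filtrations.

\emph{Step 3: lattices.} Fix $\beta$ and a small $\eta>0$. Take $\operatorname{Proj}$ of the $\beta$-th Rees algebra of $D$, normalise it in $K(t)$, and extend it trivially over $t=\infty$. We get a normal projective variety $\mathcal Z\to\mathbb P^1$ with a relatively ample line bundle $\mathcal L$. Away from $t=0$ it is the constant family $(Z,L)$.

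At a component of the fibre $t=0$, let $f$ be a local generator of $\mathcal L$. Apply Lemma \ref{lem:integral} to the point of $Y_\beta$ given by $(\xi,v/f)$, the restrictions of $\rho$, and $(t,1)$, and project to the building over $K(t)$. We get norms $y,y'$ fixed by $\pi_\beta^+,\pi_\beta^-$, with $|v/f|_y\leq1$ and $d(y,y')\leq1.01$. Move them slightly within their simplices so that they are rational. Then
\[
\log|v/f|_y\leq\eta,\qquad d(y,y')\leq1.02 .
\]
Adjoin $t^{1/e}$ for sufficiently divisible $e$, and normalise again, keeping the notation. The norms become lattices, with relative positions in $\frac1e\mathbb Z^N$. They define two reflexive extensions $\mathcal E,\mathcal E'$ of $E$ to $\mathcal Z$. The direct images of $\mathcal E\otimes\mathcal L^\ell$ and $\mathcal E'\otimes\mathcal L^\ell$ give lattices $y_\beta,y'_\beta$ in $V_\ell((t^{1/e}))$, fixed by $\pi_\beta^+,\pi_\beta^-$.

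For large $\ell$, the higher direct images of the finitely many sheaves used below vanish. The entries of the relative position of $y_\beta,y_\beta'$ are bounded independently of $\ell$. Their multiplicities are determined by the Hilbert polynomials of the sheaves $(\mathcal E+t^{a}\mathcal E')/t^{a}\mathcal E'$, $a\in\frac1e\mathbb Z$. The leading terms of these polynomials are computed at the components of the fibre $t=0$. So, to leading order, the multiplicities are $m_\ell$ times a convex combination of those of the pairs $y,y'$. Hence
\begin{equation}\label{eq:dist}
d(y_\beta,y'_\beta)\leq(1.02+o(1))\sqrt{m_\ell}.
\end{equation}

The direct image of $\gr_a\mathcal E\otimes\mathcal L^\ell$ on $\mathbb P^1$ has degree $-e\,c_{y_\beta}(\gr_a\Xi)$. The same computation for the Rees algebra gives $(\mathcal L^{d+1})=-e(d+1)s_\beta(L^d)$. By the choice of $y$, the class $\sum_a a\,c_1(\gr_a\mathcal E)+\mathcal L$ is represented by a vertical divisor which is at least $-\eta e$ times the fibre. Riemann--Roch on $\mathcal Z$, where the terms involving the ranks cancel because $\mu$ has sum zero, now gives
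\begin{equation}\label{eq:pair}
\langle y_\beta,\Xi\rangle\geq\big((d+1)s_\beta-\eta-o(1)\big)m_\ell .
\end{equation}
Finally, $\bigoplus V_\ell$ is a finitely generated $D$-module, and multiplication by an element of $\beta$-cost $b$ increases the logarithm of the norm $y_\beta$ by at most $b$. So, uniformly over all quotients $Q$ of $V_\ell$,
\begin{equation}\label{eq:quot}
\E\,c_{y_\beta}(Q)\leq(\tau+o(1))\,\ell\dim Q .
\end{equation}

\emph{Step 4: conclusion.} Let $0=W_0\subset W_1\subset\cdots$ be the Harder--Narasimhan filtration of the filtered $H$-module $V_\ell$. Write $-r_i$ for the weight per dimension of $W_i/W_{i-1}$. By Step 2, $0\leq r_1<r_2<\cdots$; put $r_0=0$. On $\bigoplus W_i/W_{i-1}$, take the induced filtration and raise the indices on the $i$-th summand by $r_i$. The result $\Xi'$ is $H$-semistable, and $|\Xi'|\leq|\Xi|$.

Let $\bar y_\beta,\bar y'_\beta$ be the induced lattices. Passing to the graded space does not increase the determinant norm of a step of $\Xi$, and it preserves that of the whole space. Therefore
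\[
\langle\bar y_\beta,\Xi'\rangle\geq\langle y_\beta,\Xi\rangle-\sum_i(r_i-r_{i-1})\,c_{y_\beta}(V_\ell/W_{i-1}).
\]
Here $\sum_i(r_i-r_{i-1})\dim(V_\ell/W_{i-1})=-\operatorname{weight}(\Xi)$. By \eqref{eq:weight}, \eqref{eq:pair} and \eqref{eq:quot},
\[
\E\langle\bar y_\beta,\Xi'\rangle\geq\big((d+1)\tau'-d\tau-\eta-o(1)\big)m_\ell .
\]
By Proposition \ref{prop:source}, \eqref{eq:weight} and \eqref{eq:dist}, the left side is at most $(1.02|\mu|/\sqrt2+o(1))m_\ell$. Letting $\ell\to\infty$ and then $\eta\to0$, we get $(d+1)\tau'-d\tau\leq\frac34|\mu|$. This inequality is unaffected by the Veronese rescaling, and $d$ is bounded independently of $\tau'$. Let $\tau'\to\tau$.
\end{proof}

\begin{prop}\label{prop:cost}
We have $\tau(A_\mu)\leq\frac45|\mu|$ for all but finitely many $\mu$.
\end{prop}

\begin{proof}
Choose homogeneous generators of $A$ of nonzero weights. These weights lie in a strictly convex cone, so the exponent vector $a$ of a monomial of weight $\mu$ has $\|a\|_1$ comparable to $|\mu|$. Fix a large integer $q$, and write $a=\ell a'+a''$, with $a'=\lfloor qa/\|a\|_1\rfloor$ and $\ell=\lfloor\|a\|_1/q\rfloor$. Then $a'$ ranges over a finite set, $a''\geq0$, and $\|a''\|_1=O(|\mu|/q+q)$. Thus $A_\mu$ is a sum of spaces $A_{\ell\mu'}F$, with $\mu'$ in a finite set, where $|\mu-\ell\mu'|$ and the costs of $F$ are $O(|\mu|/q+q)$. Apply Lemma \ref{lem:ray} to each $\mu'$.
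\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
A counterexample can be pulled back to a smooth curve, spread out over a finitely generated ring, and reduced modulo a general maximal ideal. Constant functions stay constant, and a chosen nonconstant function stays nonconstant. So we may assume $k=\Fp$.

Let $\rho_0$ be a member of the family. In the character variety $\operatorname{Spec}P(\pi)^G$, consider the closed set of points that agree with $\rho_0$ on both sides of every curve enclosing two punctures. Suppose it has a component $X$ of positive dimension. Since $\rho_0$ is defined over a finite field, its orbit under the mapping class group is finite. Hence a subgroup of finite index preserves $X$. This subgroup has finitely many orbits on curves.

For a curve $\gamma$ enclosing two punctures, let $\pi''$ be the inner group and $\pi'$ the outer one. Let $R_\gamma^{\leq b}$ be the image of $(P(\pi'')^{\leq b}\otimes P(\pi'))^G$ in $R=k[X]$. This filtration is exhaustive and depends only on $\gamma$. Refine it by a good filtration of $P(\pi'')$ with quotients $M_\mu\otimes\nabla_\mu$, in order of increasing $|\mu|$. Each $M_\mu$ is a finite module over $P(\pi'')^G$, and the invariants of both sides act on $R$ by scalars. By the vanishing of cohomology, the graded piece $\gr_\mu R$ is a finite-dimensional quotient of $M_\mu\otimes A_\mu$.

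Let $\beta$ be one of the curves attached to $\pi'$ above. Its outer group in $\pi$ contains $\pi''$ and $\pi_\beta^+$. Let $g\in M_\mu$, and let $F\in A_\mu$ have $\beta$-cost at most $b$. Again by the vanishing of cohomology, $g\otimes F$ is the leading term of an invariant in $P(\pi'')\otimes P(\pi_\beta^+)\otimes P(\pi_\beta^-)^{\leq b}$. The image of this invariant lies in $R_\beta^{\leq b}$. So, by Proposition \ref{prop:cost}, the filtrations $R_\beta$ induce mean cost at most $\frac45|\mu|$ on $\gr_\mu R$, for all but finitely many $\mu$. For $U=R_\gamma^{\leq s}$ this gives
\[
\E\,c_\beta(U)\leq\tfrac45c_\gamma(U)+O(1).
\]
Since $\dim R=\infty$, we have $c_\gamma(U)\to\infty$ as $s\to\infty$. As there are finitely many orbits of curves, we can fix $s$ so large that for every $\gamma$ some $\beta$ has $c_\beta(U)<c_\gamma(U)$. Then
\[
\int_0^s\dim R_\beta^{\leq b}\,db\ \geq\ s\dim U-c_\beta(U)\ >\ s\dim U-c_\gamma(U)=\int_0^s\dim R_\gamma^{\leq b}\,db .
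\]
But the last integral takes only finitely many values as $\gamma$ varies, and we may choose $\gamma$ to maximise it. This is a contradiction.
\end{proof}

We will use the theorem in the following form, over any algebraically closed field. A move on tuples is \emph{admissible} if it inverts an entry other than the first, multiplies such an entry on either side by another entry or its inverse, or conjugates the first entry by another entry or its inverse.

\begin{cor}\label{cor:crit}
A family of $n$-tuples in $\GL_N$ is constant if, after any sequence of admissible moves, it is constant on every set of three entries.
\end{cor}

\begin{proof}
We show by induction on $j\geq4$ that any $j$ entries of any admissible transform give a constant family. Append the inverse of their product, to get a family on the sphere with $j+1$ punctures. Call the entry coming from the first one, if present, distinguished. Deleting any undistinguished entry from the $(j+1)$-tuple gives, up to order, $j$ entries of an admissible transform. This remains true after a braid move $(a,b)\mapsto(aba^{-1},a)$, as one sees by first deleting an undistinguished entry other than $a,b$. Each side of a curve enclosing two punctures is generated by at most $j-1$ entries of a braid transform. So Theorem \ref{thm:rigid} applies.
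\end{proof}

\section{Algebraic Groups}\label{sec:alg}

\subsection{Tori}

\begin{lem}\label{lem:rank}
Let $\Omega$ be algebraically closed, let $a,b\in\GL_N(\Omega)$, let $\lambda$ be a cocharacter of $\GL_N$ over $\Omega$, and let $t$ be transcendental over $\Omega$. Then the Zariski closure of the group generated by $g=a\lambda(t)$ and $h=b\lambda(t)^{-1}$ contains a conjugate of $\lambda$.
\end{lem}

\begin{proof}
Work over a sufficiently large finite extension of $\Omega(t)$. At each place, $o$ is the midpoint of the segment $\sigma=[g^{-1}o,h^{-1}o]$. Let $W$ be an invariant subspace, with Pl\"ucker vector $w$. Convexity of $y\mapsto\log|w|_y$ on $\sigma$ gives $|\det(gh|_W)|\geq1$ at every place. By the product formula, equality holds everywhere.

Fix a place over $t=0$. There $\sigma$ has direction $\lambda$, and $\log|w|_y$ is affine on $\sigma$. In an eigenbasis of $\lambda$, this function is the maximum of the affine functions given by the Pl\"ucker coordinates. So one coordinate is maximal along the whole of $\sigma$. It follows that $W$ is the image of a coordinate subspace under a unipotent matrix that fixes $\sigma$ pointwise. Hence $\sigma$ induces a segment with the same relative position on the graded space. Repeating this along a composition series, we may assume that the representation is semisimple. This does not change the maximal torus of the Zariski closure $R$, up to conjugacy.

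A completely reducible subgroup is conjugate to one defined over $\Omega$ (see \cite[Theorem 10.3]{Mar03} for positive characteristic). So $R$ preserves a closed convex copy $\mathcal C$ of the extended building of $R^0$. Any segment in $\mathcal C$ lies in an apartment of $\mathcal C$, and therefore has the direction of a real cocharacter of $R$. The distance to $\mathcal C$ is convex and takes the same value at the endpoints and the midpoint of $\sigma$, so it is constant on $\sigma$. By \cite[II.2.12]{BH99}, $\sigma$ and its projection to $\mathcal C$ are opposite sides of a flat rectangle. They therefore have the same relative position.
\end{proof}

We now take $G$ as in Theorem \ref{thm:alg}, over a field $k$, and identify it with its image in $\GL(V)$ for a nontrivial irreducible module $V$. This does not affect Zariski density. Let $X$ be the closure of the orbit. The group $\Aut(F_n)$ permutes its components transitively. Call a tuple over an algebraically closed extension $\Omega$ of $k$ \emph{generic} if it is a generic point of a component of $X$. Nielsen transforms of generic tuples are generic. Generic tuples generate dense subgroups, so they act irreducibly on $V$, and one of them has a first entry of infinite order.

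For a generic $x$ and a set of indices $I$, let $H_I$ be the closure of $\langle x_i:i\in I\rangle$. Let $R_I$ be its image in the semisimplification of $V$ as an $H_I$-module, and let $U_I$ be the identity component of the kernel. Thus $R_I^0$ is reductive and $U_I$ is unipotent. If $i\notin I$ and $h,h'\in H_I$, then replacing $x_i$ by $hx_ih'$ gives a point of $X$; we call this \emph{twisting}. Suppose $(h,h')$ is the generic point of an irreducible variety through $(1,1)$. Then the new tuple specialises to $x$. So it is generic in the same component, and is a Galois conjugate of $x$.

\begin{lem}\label{lem:sat}
If $B\subseteq I$ and $3\leq|B|\leq|I|\leq5$, then $H_B^0$ maps onto $R_I^0$. Consequently $H_I^0=U_IH_B^0$ and $U_B=(H_B\cap U_I)^0$.
\end{lem}

\begin{proof}
Let $J$ be a pair of indices disjoint from a set $I'$. For a cocharacter $\lambda$ of $H_{I'}$, twist the two entries of $J$ by $\lambda(t)$ and $\lambda(t)^{-1}$. By Lemma \ref{lem:rank}, $\lambda$ is conjugate into a maximal torus of $H_J$. A lattice is not a finite union of sublattices of smaller rank, so $\operatorname{rank}H_{I'}\leq\operatorname{rank}H_J$. As $n\geq7$, it follows that all the groups $H_{I'}$ with $2\leq|I'|\leq5$ have the same rank.

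We may assume $|I|=5$. Fix a pair $J\subseteq B$, and use bars for images in $R_I$. Since $\overline H_J$ contains a maximal torus, it has only finitely many closed overgroups in $R_I$. Let $a,b\in I\setminus J$ be distinct, and twist $x_a$ by a generic element of $H^0_{J\cup b}$. This does not change $H_I$. The new image of $H_{J\cup a}$ is one of those finitely many overgroups, so it contains the entire coset $\bar x_a\overline H{}^0_{J\cup b}$. It therefore contains $\overline H_{J\cup a}$ and $\overline H{}^0_{J\cup b}$. By Galois conjugacy it has the same dimension as $\overline H_{J\cup a}$. So, by symmetry, $\overline H{}^0_{J\cup a}$ does not depend on $a$. It is then normal in $R_I$ and contains a maximal torus, so it equals $R_I^0$.
\end{proof}

\subsection{Unipotent Radicals}

\begin{lem}\label{lem:glue}
Let $x(t)$ be a family of points of $X$ over the affine line, with $x(0)$ generic. Let $|B|=3$ and $I=B\cup\{a,b\}$. If the family is constant on $B\cup a$ and on $B\cup b$, then it is constant on $I$.
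\end{lem}

\begin{proof}
The tuple $x(t)$ over $K=\overline{\Omega(t)}$ is generic. Let $F_I$ be the free group on $I$. Let $\Gamma$ be the preimage of $R_I^0$, and put $\Gamma_J=\Gamma\cap F_J$ for $J\subseteq I$. Let $\sigma_1,\dots,\sigma_s$ be the distinct irreducible constituents of $V$ as a $\Gamma$-module. By Lemma \ref{lem:sat}, they remain irreducible and distinct on $\Gamma_B$. So $\Gamma_B$ spans the algebra $\mathfrak A=\prod\operatorname{End}(\sigma_i)$.

Let $\phi\in\Aut(K/\Omega)$. The elements of $\Gamma_{B\cup a}$ and $\Gamma_{B\cup b}$ have eigenvalues in $\Omega$. So, by Brauer--Nesbitt and Schur's lemma, $\phi\sigma_i$ is conjugate to a representation $\sigma_i'$ which equals $\sigma_i$ on both subgroups. Conjugation on $\Gamma$ induces two actions of $F_I$ on $\mathfrak A$, through $(\sigma_i)$ and through $(\sigma_i')$. They agree, because each generator normalises $\Gamma_{B\cup a}$ or $\Gamma_{B\cup b}$. Hence $\sigma'_i(w)$ is a scalar multiple of $\sigma_i(w)$ for every $w\in\Gamma$.

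If $\phi$ fixes $t$, then $\phi\sigma_i$ is a constituent of $V$, so it is isomorphic to $\sigma_i$. Thus $\det\sigma_i(w)$ is purely inseparable over $\Omega(t)$. It and its inverse are integral over $\Omega[t]$, so it lies in $\Omega$. For arbitrary $\phi$, the scalars above are therefore roots of unity of order dividing $\dim\sigma_i$. So the characteristic polynomial of $\sigma_i(w)^{\dim\sigma_i}$ is fixed by $\Aut(K/\Omega)$. As $\Gamma$ has finite index, all elements of $F_I$ have eigenvalues in $\Omega$.
\end{proof}

\begin{lem}\label{lem:absorb}
Let $x$ be generic, $|A|=4$, $i\notin A$ and $u,u'\in U_A$. Then there is $g\in\GL(V)$ which commutes with $x_j$ for all $j\neq i$ and satisfies $gx_ig^{-1}=ux_iu'$.
\end{lem}

\begin{proof}
Join $(1,1)$ to $(u,u')$ by a line in the affine space $U_A^2$, and twist $x_i$ along it. The resulting family is constant on sets of indices avoiding $i$. By Lemma \ref{lem:sat} it is also constant on $A\cup i$. Exchanging one index at a time, Lemma \ref{lem:glue} shows that it is constant on all sets of four indices, and then on all sets of five. So after an elementary Nielsen move it is constant on all sets of four, and we can repeat the argument. By Corollary \ref{cor:crit} the family is constant. Since $x$ is irreducible, all its members are conjugate to $x$.
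\end{proof}

The next lemma is the key step. Its proof shows that an entry can be twisted by its own torus, an operation that Nielsen moves do not directly provide.

\begin{lem}\label{lem:self}
Let $x$ be generic, and suppose that $c=x_1$ has infinite order. Then $H_{\{1\}}$ has a nontrivial cocharacter $\lambda$, and $\lambda$ takes values in $H_B$ for every set $B$ of three indices.
\end{lem}

\begin{proof}
Let $\lambda$ be any cocharacter of $H_{\{1\}}$, and assume $1\notin B$. By Lemma \ref{lem:sat} there is a cocharacter $s$ of $H_B$ with the same image as $\lambda$ in $R_{B\cup1}$. We will show that $s=\lambda$.

The eigenvalues of $cs(t)$ are $\alpha t^{j}$, where $\alpha$ is an eigenvalue of $c$ and $j$ is the weight of $\lambda$ on its generalised eigenspace. For transcendental $t$, let $P_j(t)$ be the spectral projection of $cs(t)$ for the eigenvalues with exponent $j$. It is a rational function of $t$, regular at $t=1$, where it is the weight projection of $\lambda$. The cocharacter $t'\mapsto\sum t'^jP_j(t)$ lies in the closure of $\langle cs(t)\rangle$, and has the same image as $\lambda$ in $R_{B\cup1}$. Define a family through $x$ by
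\[
\Phi(x)=(cu(t),x_2,\dots,x_n),\qquad u(t)=s(t)\sum_jt^{-j}P_j(t)\in U_{B\cup1}.
\]
Its first entry is a polynomial in $cs(t)$. We make three observations.

(i) \emph{Up to conjugacy, $\Phi(x)$ does not depend on $(B,s)$.} It is enough to compare two choices $s,s'$ whose index sets lie in one set $A\not\ni1$ of size four. Then $s(t)^{-1}s'(t)\in U_A$. Apply Lemma \ref{lem:absorb} to the generic tuple $(cs(t),x_2,\dots,x_n)$.

(ii) \emph{$\Phi(x)$ is constant on every set of four indices.} If the set contains $1$, take $B$ to consist of the other three.

(iii) \emph{For an admissible move $\psi$, the tuples $\psi\Phi(x)$ and $\Phi(\psi x)$ are conjugate.} Here $\lambda$ is conjugated along with $c$. If $\psi$ conjugates $c$ by $x_j^{\pm1}$, choose $B\ni j$; the two tuples are then equal. If $\psi$ changes $x_i$, where $i\neq1$, choose $B\not\ni i$. They are again equal, unless $\psi$ multiplies $x_i$ by the first entry or its inverse. In that case they differ by multiplying the $i$-th entry by an element of $U_{B\cup1}$. Apply Lemma \ref{lem:absorb} to the generic tuple obtained from $\psi x$ by replacing $c$ with $cs(t)$. The element $g$ it provides commutes with $cs(t)$, hence with $cu(t)$, and so conjugates one tuple to the other.

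By Corollary \ref{cor:crit}, $\Phi(x)$ is constant, so it is conjugate to $x$. A conjugating element carries $P_j(1)$ to $P_j(t)$, as these are corresponding spectral projections of the first entries. Hence the tuples
\[
(c\lambda(t),x_2,\dots,x_n)\quad\text{and}\quad(cs(t),x_2,\dots,x_n)
\]
are conjugate for generic $t$. The second is irreducible for \emph{every} $t\neq0$, since it generates a dense subgroup of $G$. So the two are conjugate for every $t\neq0$, and the intertwiners form a line bundle on $\mathbb G_m$. It follows that each $P_j(t)$ is regular on $\mathbb G_m$.

It is also regular at $\infty$. Let $V_{\geq j}$ be the sum of the weight spaces of $s$ of weight at least $j$, and put $r=\dim V_{\geq j}$. The compression of $c$ to $V_{\geq j}$ is invertible, because $c$ commutes with $s$ on the composition factors of $H_{B\cup1}$. So $\bigwedge^r(cs(t))$, divided by the top power of $t$, tends to an operator of rank one with nonzero trace. Hence the image and the kernel of $\sum_{i\geq j}P_i(t)$ tend to complementary subspaces. The same argument applies at $0$. Thus each $P_j$ is constant, so $s$ commutes with $\lambda$. Then $s\lambda^{-1}$ is a cocharacter of a unipotent group, and $s=\lambda$.

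It remains to show that a nontrivial $\lambda$ exists. If not, the characteristic is zero and the unipotent part $c_u$ is nontrivial. By twisting and Lemma \ref{lem:sat}, the image of $c$ in $R_{B\cup1}$ is Galois conjugate to a generic element of its component, so it is semisimple. Hence $c_u\in U_{B\cup1}$. The family $(c\,c_u^t,x_2,\dots,x_n)$ satisfies (ii) and (iii), by the same proofs with $s=1$. So all its members are conjugate to $x$, which is absurd for $t=-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Take $x$ as in Lemma \ref{lem:self}, and consider the set of cocharacters that take values in $H_B$ for every triple $B$. We claim that it is stable under conjugation by each $x_j^{\pm1}$. Let $\lambda$ belong to it, and let $\lambda'$ be such a conjugate. Clearly $\lambda'$ lies in $H_B$ if $j\in B$. Otherwise put $A=B\cup j$, and choose a triple $B'$ disjoint from $A$.

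Let $u\in U_A$. Three applications of Lemma \ref{lem:absorb} give an element that centralises $H_A$ and acts on $H_{B'}$ as conjugation by $u$. Since $\lambda$ lies in both groups, it commutes with $u$. So $\lambda$ centralises $U_A$, and hence so does $\lambda'$. By Lemma \ref{lem:sat}, $\lambda'$ is $U_A$-conjugate to a cocharacter of $H_B$. It therefore lies in $H_B$, proving the claim.

These cocharacters generate a nontrivial closed connected subgroup normalised by a dense subgroup of $G$. So $H_B=G$ for every triple $B$. Twisting the entries outside one triple by independent generic elements of $G$, and then the three remaining entries, shows that $X=G^n$.
\end{proof}

\section{Finite Simple Groups}\label{sec:fin}

As in \cite{AG08}, we pass to finite groups through the work of Larsen and Pink. Fix an irreducible root system, and let $G$ be the adjoint Chevalley group, in its adjoint representation. Call a subgroup \emph{$D$-general} if no nonzero regular function on $G$ of degree at most $D$ vanishes on it. For a subgroup given by generators, this can be tested on words of length bounded in terms of $D$. So it is an open condition on the generators, of complexity independent of the field.

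For a Steinberg endomorphism $F$ of $G(\Fp)$, put $S_F=(G^F)'$. Let $q_F$ be the real number for which $F^j$ is a standard Frobenius map for the field of size $q_F^j$, for some $j$. We use the following facts, in which the constants do not depend on $p$.

\begin{enumerate}
\item[(a)] For each $D$, the group $S_F$ is $D$-general if $q_F$ is large \cite[\S3]{LP11}.
\item[(b)] There is $D_0$ such that every finite $D_0$-general subgroup lies between $S_F$ and $G^F$ for some $F$ \cite[Theorem 0.5]{LP11}.
\item[(c)] A proper subvariety of bounded complexity of $G$, or of $G^2$, contains a proportion $O(1/q_F)$ of $S_F$, or of $S_F^2$ \cite[Theorems 4.2 and 4.3]{LP11}.
\item[(d)] If $q_F$ is large, a Steinberg endomorphism that is trivial on $S_F$ is a power of $F$ \cite[Lemma 2.5.7]{GLS98}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite{AG08} there is only one Nielsen class when $n$ is large in terms of $r$. So we may fix $n$, as well as the root system. For $n\geq6$, all tuples in which three entries generate $S$ are Nielsen equivalent, since the other entries can be changed at will. We show that each tuple in the theorem is equivalent to one of these.

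Suppose not, and take a sequence of counterexamples in which the order of the first entry tends to infinity. Their ultraproduct is a tuple over an algebraically closed field, with a first entry of infinite order. By (a) it generates a Zariski dense subgroup. For each $D$, the $D$-general pairs form a nonempty open set, by (a) and the two-generation of the simple groups of Lie type. By Theorem \ref{thm:alg}, almost every tuple of the sequence is thus equivalent to one whose first two entries generate a $D$-general subgroup.

In each of these Nielsen classes, consider the tuples whose first two entries $a,b$ generate a $D_0$-general subgroup. Choose one for which the endomorphism $F$ given by (b) has $q=q_F$ maximal. By the previous paragraph, $q\to\infty$ along the ultrafilter.

Let $c$ be another entry. By (b) and (d), $\langle a,b,c\rangle$ lies between $S_{F^j}$ and $G^{F^j}$ for some $j$. We claim that $j\leq2$. Let $g,g'$ be two further entries. For any $h,h'\in S_{F^j}$, Nielsen moves replace them by $gh,g'h'$. By (c), all but a proportion $O(q^{-j})$ of these pairs are $D_0$-general. The subfields of $\Fp$ of size at most $q^2$ contain at most $2q^2$ elements in all, and the trace is a nonconstant function on $G$. So $\operatorname{tr}(gh)$ lies in such a subfield for only a proportion $O(q^{2-j})$ of the $h$. If $j\geq3$, some pair avoids both exceptional sets. For any $F'$, the traces on $G^{F'}$ lie in a field of size at most $q_{F'}^2$. So this pair contradicts the maximality of $q$.

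Now choose $c$ with $j\in\{1,2\}$ as large as possible. All the entries lie in $G^{F^j}$, and $S$ is perfect. Hence $S\leq S_{F^j}\leq\langle a,b,c\rangle$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
A finitely generated virtually unipotent group in characteristic $p$ is finite.

(1) The representation is defined over a finitely generated $\Fp$-domain, so it is a family. By Corollary \ref{cor:crit} it is constant. Its semisimplification is therefore defined over a finite field, and its image is virtually unipotent.

(2) Let $x$ be the image of a basis of the inner automorphisms. All Nielsen transforms of $x$ are conjugate, so each word has a constant characteristic polynomial on the closure of the orbit. Suppose that the closure of the group generated by three entries has a nontrivial cocharacter $\lambda$, and let $a,b$ be two other entries. Then $(a\lambda(t),b\lambda(t)^{-1})$ is a constant family. By Lemma \ref{lem:integral} it fixes a norm $y$ at a place over $t=0$. So $y$ is equidistant from $\lambda(t)^{-1}o$, $o$ and $\lambda(t)o$, which is impossible in a CAT(0) space. Thus every free factor of rank three has virtually unipotent image, and (1) applies.

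(3) Suppose there are infinitely many such groups $S$, which we may take to have one root system. The subgroup $\mathrm{SAut}(F_n)$ of index two in $\Aut(F_n)$ is perfect, and $\mathrm{Out}(S)$ is solvable. So $\mathrm{SAut}(F_n)$ acts on $S$ by inner automorphisms, and the inner automorphisms of $F_n$ map onto $S$. In the ultraproduct we get a linear representation of $\mathrm{SAut}(F_n)$ under which, by (a), the inner automorphisms have Zariski dense image in $G$. Induce it to $\Aut(F_n)$. In positive characteristic this contradicts (2), and in characteristic zero it contradicts \cite[Theorem 1.2]{Han26}.
\end{proof}

\end{document}
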